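\documentclass[a4paper,10pt]{article}

\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{titlesec}
\titleformat{\section}{\normalfont\fillast\scshape}{\thesection.}{.5em}{}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection.}{.5em}{}[.]
\renewcommand\labelenumi{(\textit{\roman{enumi}})}
\renewcommand\theenumi\labelenumi

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\hd}{hd}
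\newcommand{\Homb}{\Hom^\bullet}
\newcommand{\Ex}{\mathrm{E}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\rH}{\mathsf{H}}
\newcommand{\rS}{\mathsf{S}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\uc}{\underline{c}}
\newcommand{\uu}{\underline{u}}
\newcommand{\uom}{\underline{\omega}}
\newcommand{\CC}{\mathbb{C}}

\title{\bfseries The word problem for Artin groups in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We encode the Rouquier complexes over a zigzag algebra by polynomially many real numbers, on which the generators of the Artin group act by piecewise linear formulas. As a consequence, the word problem and the membership problem for parabolic subgroups can be solved in polynomial time in every Artin group, even when the Coxeter matrix is part of the input.
\end{abstract}

\section*{Introduction}
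The word problem is one of the oldest questions about Artin groups. In spherical type it was solved by Brieskorn--Saito \cite{BS} and Deligne \cite{Del}, and in Euclidean type by McCammond and Sulway \cite{MS}. Quadratic algorithms are known in spherical type \cite{Cha}, in large type \cite{HR}, in type FC \cite{HO}, and whenever the diagram has no subdiagram $A_3$ or $B_3$ \cite{BCHMR}.

Artin groups also act on categories, through the complexes of Rouquier \cite{Rou} and their analogues over zigzag algebras \cite{KS,HK}. Heng and Licata \cite{HL} constructed the latter for all Coxeter matrices. A recent preprint of OpenAI \cite{OAI} shows that a framed version of this action detects the standard parabolic subgroups, and deduces that the word problem is decidable in every Artin group. No complexity bound is given there. The algorithm writes down a minimal complex, which can be exponentially large even for a free group (see Remark \ref{rmk_exp}). To our knowledge, no subexponential algorithm was known in general.

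In this paper we show that the size of this complex can be computed without writing it down. This gives the following result, proved as Theorem \ref{thm_main}.

\begin{thm*}
There is a polynomial-time algorithm which takes a Coxeter matrix on a finite set $S$, a subset $X\subset S$ and a word in the standard generators and their inverses, and decides whether the word represents an element of the parabolic subgroup $A_X$. For a fixed Artin group and words of length $n$, the problem can be solved in $O(n^5)$ bit operations.
\end{thm*}

The case $X=\emptyset$ is the word problem. The proof relies on the detection theorem of \cite{OAI}, which we state as Theorem \ref{thm_OAI}.

One step of our proof resembles the method of Maltoni \cite{Mal}. He studies Rouquier complexes through their dg morphism spaces, filtered by an order for which the differential is monotone, and reads the cohomology off the subquotients. We use such a filtration in the opposite direction. The cohomology of the endomorphism complex of a Rouquier complex is known in advance, and it is so small that the linear pieces of the complex, called \emph{layers}, have no self-extensions. This forces certain linear maps to have ranks given by a formula in $+$, $-$ and $\max$. It is then enough to record, for each layer, the dimensions of its successive socles.

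The resulting coordinates play the role of Dynnikov's coordinates for braids \cite{Dyn}. Several ingredients have known counterparts. The rigidity of the cohomology of a spherical object appears in Ishii--Uehara \cite{IU}, and Lemma \ref{lem_Mukai} is an argument of Mukai \cite{Muk}. For integral matrices, formula \eqref{eq_peel} is the one describing the crystal $B(\infty)$ in \cite{NZ}; this crystal was related to preprojective algebras by Kashiwara and Saito \cite{KSa}. The effect of a generator is close to the reflection functors of Baumann--Kamnitzer \cite{BK} and to Park's braid group action on the extended crystal in finite type \cite{Park}. We prove directly all that we need of these.

\section{Review of Rouquier complexes over zigzag algebras}
This section fixes the notation and states the results of \cite{OAI} that we use. All vector spaces are over $\CC$.

\subsection{Coxeter matrices and Artin groups}
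Let $(m_{st})$ be a Coxeter matrix on a finite set $S$. The \emph{Artin group} $A$ has generators $\sigma_s$, for $s\in S$, and relations
\[
\underbrace{\sigma_s\sigma_t\sigma_s\cdots}_{m_{st}}=\underbrace{\sigma_t\sigma_s\sigma_t\cdots}_{m_{st}}\qquad\text{for $s\ne t$ with $m_{st}<\infty$.}
\]
For $X\subset S$, let $A_X$ be the subgroup generated by the $\sigma_s$ with $s\in X$. A \emph{braid word} $\uom$ is a word in the letters $\sigma_s^{\pm1}$.

\subsection{Weighted zigzag algebras}
Let $\Gamma=\bigsqcup_{s\in I}\Gamma_s$ be a finite set of \emph{vertices}, partitioned according to a set $I$ of \emph{colors}. Let $C=(C_{st})_{s,t\in I}$ be a real matrix with $C_{ss}=2$.

\begin{dfn}
A \emph{weighted zigzag algebra} with matrix $C$ is a finite dimensional graded algebra $Z=Z^0\oplus Z^1\oplus Z^2$, with real \emph{weights} $w_\alpha\ge1$ for $\alpha\in\Gamma$, such that:
\begin{enumerate}
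\item $Z^0$ has a basis of orthogonal idempotents $e_\alpha$, and $Z^2$ has a basis of elements $z_\alpha\in e_\alpha Ze_\alpha$, for $\alpha\in\Gamma$;
\item there is a linear form $\tau$ on $Z$, vanishing on $Z^0\oplus Z^1$, such that the pairing $\tau(xy)$ is symmetric and nondegenerate;
\item the number $n_{\alpha\beta}=\dim e_\alpha Z^1e_\beta$ is zero when $\alpha$ and $\beta$ have the same color, and
\begin{equation}\label{eq_weights}
\sum_{\beta\in\Gamma_t}n_{\alpha\beta}w_\beta=-C_{st}w_\alpha\qquad\text{for $\alpha\in\Gamma_s$ and $t\neq s$.}
\end{equation}
\end{enumerate}
\end{dfn}

\begin{rmk}\label{rmk_discrete}
The same algebra always has a second such structure, which we call the \emph{discrete coloring}. Each vertex is its own color, all weights are $1$, and the matrix has the integer entries $2\delta_{\alpha\beta}-n_{\alpha\beta}$.
\end{rmk}

\subsection{Complexes and morphism spaces}\label{subs_complexes}
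Put $P_\alpha=Ze_\alpha$. By a \emph{complex} we mean a bounded complex of finitely generated graded projective $Z$-modules, whose differential preserves the internal degree. We write it as
\[
E=\bigoplus_{\alpha\in\Gamma}P_\alpha\otimes V_\alpha,
\]
where $V_\alpha=V_\alpha(E)$ is graded by the cohomological and the internal degree. The homogeneous elements of the $V_\alpha$ are the \emph{generators} of $E$. The \emph{level} of a generator is the sum of its two degrees.

Let $\Homb(E,E')$ be the complex of $Z$-linear maps of all bidegrees. A map has \emph{length} $j$ if it sends the generators of $E$ into $\bigoplus_\beta Z^je_\beta\otimes V_\beta(E')$. Every map is the sum of its components of length $0$, $1$ and $2$. Applying $\tau$ to the supertrace of a composition gives a perfect pairing
\begin{equation}\label{eq_pairing}
\Homb(E,E')\otimes\Homb(E',E)\longrightarrow\CC,
\end{equation}
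which pairs length $j$ with length $2-j$. As $\tau$ is symmetric, the two differentials are adjoint up to sign.

The component $d_j$ of length $j$ of the differential of $E$ changes the level of generators by $1-j$. The complex is \emph{minimal} if $d_0=0$. By Gaussian elimination, every complex is homotopy equivalent to a minimal one. This \emph{minimal model} is unique up to isomorphism.

\subsection{Rouquier complexes}
For $\alpha\in\Gamma$, consider the complexes of graded bimodules
\[
F_\alpha=\big[Ze_\alpha\otimes e_\alpha Z\longrightarrow Z\big],\qquad
F_\alpha^{-1}=\big[Z\longrightarrow Ze_\alpha\otimes e_\alpha Z\langle-2\rangle\big].
\]
Here $Z$ lies in cohomological degree $0$, the maps are the multiplication and its dual, and $\langle-2\rangle$ lowers the internal degree by two. Let $F_s^{\pm1}$ be the tensor product of the $F_\alpha^{\pm1}$ for $\alpha\in\Gamma_s$. Since $e_\alpha Ze_\beta=0$ for distinct vertices of one color, this is again a complex with two terms, one of which is $Z$. A braid word $\uom$ gives a tensor product $F_{\uom}$. We omit the sign $\otimes_Z$.

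\begin{thm}[{\cite[\S\,1.2 and \S\,2]{OAI}}]\label{thm_OAI}
Let $X\subset S$. Extend the Coxeter matrix to $I=S\sqcup\{f,o\}$ by putting $m_{sf}=2$ for $s\in X$, $m_{sf}=3$ for $s\in S\setminus X$, and $m_{so}=3$ for $s\neq o$. Let $C_{st}=-2\cos(\pi/m_{st})$, with $\pi/\infty=0$. There is a weighted zigzag algebra with matrix $C$, having a vertex of weight $1$ in each color, such that:
\begin{enumerate}
\item\label{item_inverse} $F_\alpha$ and $F_\alpha^{-1}$ are mutually inverse up to homotopy;
\item up to homotopy, $F_{\uom}$ only depends on the element $x\in A$ represented by $\uom$, so that we can denote it by $F_x$;
\item\label{item_detect} $x\in A_X$ if and only if $F_xP_\gamma\simeq P_\gamma$ for all $\gamma\in\Gamma_f$.
\end{enumerate}
\end{thm}

\begin{rmk}
In \cite{OAI} the vertices of each color are indexed by the simple objects of a product of Temperley--Lieb--Jones categories. The weights are their dimensions, which are products of numbers $\sin(a\pi/m)/\sin(\pi/m)$ with $0<a<m$. Equation \eqref{eq_weights} is written there as $\widetilde C\phi=\phi C$, and part \ref{item_detect} as $H(S,1)=A_X$. The set $\Gamma$ can be exponentially large in terms of the Coxeter matrix, but our uniform algorithm will only involve $C$.
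\end{rmk}

\section{Coordinates for Rouquier complexes}
From now on $Z$ is the algebra of Theorem \ref{thm_OAI}, with either its given coloring or the discrete one. Fix a \emph{base color} $g$. For a word $\uom$ in the letters $\sigma_s^{\pm1}$, where $s$ runs over the colors, put
\[
E_{\uom}=\bigoplus_{\gamma\in\Gamma_g}\big(\text{minimal model of }F_{\uom}P_\gamma\big).
\]
All the constructions below are made summand by summand. Hence each vector space that we attach to $E_{\uom}$ has a decomposition $V=\bigoplus_\gamma V^{(\gamma)}$, and we define its \emph{weighted dimension} as
\[
|V|=\sum_{\gamma\in\Gamma_g}w_\gamma\dim V^{(\gamma)}.
\]

\subsection{The length filtration}
A complex is \emph{linear} if $d=d_1$. If $M$ and $N$ are linear, the differential of $\Homb(M,N)$ raises the length by exactly one. Let $\Ex^j(M,N)$ be its cohomology in length $j$, for $j=0,1,2$. By \eqref{eq_pairing} we have
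\begin{equation}\label{eq_duality}
\Ex^j(M,N)\cong\Ex^{2-j}(N,M)^*.
\end{equation}

\begin{dfn}
A linear complex $M$ is \emph{rigid} if $\Ex^1(M,M)=0$.
\end{dfn}

If $E$ is minimal, then $d_1^2=0$, so $\gr E=(E,d_1)$ is a linear complex. It is the direct sum of its \emph{layers} $M^k$, where $M^k$ is spanned by the generators of level $k$. An isomorphism of minimal complexes induces isomorphisms of the layers, through its component of length $0$.

Let $E$ and $E'$ be minimal. The differential of $\Homb(E,E')$ is $D_1+D_2$, where $D_j$ is the graded commutator with $d_j$ and raises the length by $j$. Thus $D_2$ induces a map
\[
\delta:\Ex^0(\gr E,\gr E')\longrightarrow\Ex^2(\gr E,\gr E').
\]

\begin{lem}\label{lem_filtration}
The kernel of $\delta$ consists of the components of length $0$ of the closed maps $E\to E'$. The total dimension of the cohomology of $\Homb(E,E')$ is
\[
\dim\ker\delta+\dim\Ex^1(\gr E,\gr E')+\dim\coker\delta.
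\]
\end{lem}
\begin{proof}
A map $\phi_0+\phi_1+\phi_2$ is closed if and only if $D_1\phi_0=0$ and $D_2\phi_0+D_1\phi_1=0$. This gives the first claim. It also shows that the rank of $D_1+D_2$ is the rank of $D_1$ plus the rank of $\delta$, which gives the second.
\end{proof}

\begin{thm}[Rigidity of the layers]\label{thm_rigid}
The layers of $E_{\uom}$ are rigid. Moreover, the component of length $0$ of any closed endomorphism of $E_{\uom}$ is a linear combination of the projections onto the summands indexed by $\Gamma_g$.
\end{thm}
\begin{proof}
Let $q$ be the number of vertices in $\Gamma_g$. The endomorphism algebra of $\bigoplus_{\gamma\in\Gamma_g}P_\gamma$ has the $e_\gamma$ and the $z_\gamma$ as a basis. By Theorem \ref{thm_OAI} \ref{item_inverse}, the cohomology of $\Homb(E_{\uom},E_{\uom})$ therefore has dimension $2q$. The source and the target of $\delta$ have the same dimension by \eqref{eq_duality}, so Lemma \ref{lem_filtration} gives
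\[
2q=2\dim\ker\delta+\dim\Ex^1(\gr E_{\uom},\gr E_{\uom}).
\]
The $q$ projections are linearly independent elements of $\ker\delta$. Hence they span it, and $\gr E_{\uom}$ is rigid. So are its direct summands.
\end{proof}

\subsection{Heads and socles}
Let $M$ be linear and let $\alpha\in\Gamma_s$. The complex $\Homb(P_\alpha,M)=e_\alpha M$ has the form
\begin{equation}\label{eq_local}
V_\alpha\xrightarrow{\ \out\ }U_\alpha\xrightarrow{\ \inn\ }V_\alpha,\qquad U_\alpha=\bigoplus_\beta e_\alpha Z^1e_\beta\otimes V_\beta,
\end{equation}
where the last term stands for $z_\alpha\otimes V_\alpha$. The space $U_\alpha$ involves no generator of color $s$. The map $\out$ is the differential on $V_\alpha$. Since $e_\alpha Z^1e_\beta$ is dual to $e_\beta Z^1e_\alpha$, the map $\inn$ is equivalent to the datum of all the components of the differential with target $P_\alpha\otimes V_\alpha$. We put
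\[
\soc_\alpha(M)=|\ker\out|,\qquad \hd_\alpha(M)=|\coker\inn|,\qquad \chi_\alpha(M)=2|V_\alpha|-|U_\alpha|.
\]

\begin{dfn}
Let $s$ be a color. The complex $\rS_sM$ is the quotient of $M$ obtained by replacing $V_\alpha$ with $V_\alpha/\ker\out$ for all $\alpha\in\Gamma_s$. The complex $\rH_sM$ is the subcomplex of $M$ obtained by replacing $V_\alpha$ with $\im\inn$ for all $\alpha\in\Gamma_s$. We say that $\rS_s$ \emph{removes the socle}, and $\rH_s$ \emph{removes the head}, of color $s$.
\end{dfn}

For any colors $s$ and $t$, possibly equal, we have
\begin{equation}\label{eq_commute}
\rH_t\rS_sM\cong\rS_s\rH_tM,
\end{equation}
as both sides are the image of $\rH_tM\to\rS_sM$. For the left hand side, this holds because $\rH_t$ gives the smallest subcomplex spanned by generators which contains all those of color different from $t$. For the right hand side, it holds because the kernel of this map is spanned by the closed generators of color $s$ of $\rH_tM$.

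\begin{lem}\label{lem_Mukai}
If $M$ is rigid, then $\rS_sM$ and $\rH_sM$ are rigid.
\end{lem}
\begin{proof}
Let $M'\subset M$ be a subcomplex spanned by generators, with quotient $M''$, and suppose that $\Ex^0(M',M'')=0$. We claim that $M'$ and $M''$ are rigid. Let $K\subset\Homb(M,M)$ consist of the maps preserving $M'$. There are exact sequences of complexes, graded by length:
\begin{gather*}
0\to K\to\Homb(M,M)\to\Homb(M',M'')\to0,\\
0\to\Homb(M'',M')\to K\to\Homb(M',M')\oplus\Homb(M'',M'')\to0.
\end{gather*}
By the first, $H^1(K)$ embeds in $\Ex^1(M,M)=0$. By \eqref{eq_duality} we have $\Ex^2(M'',M')=0$, so the second shows that $H^1(K)$ surjects onto $\Ex^1(M',M')\oplus\Ex^1(M'',M'')$. This proves the claim.

If $M''=\rS_sM$, then $M'$ is a sum of shifts of the $P_\alpha$ with $\alpha\in\Gamma_s$. We have $\Ex^0(P_\alpha,M'')=0$, because $\out$ is injective for $M''$. If $M'=\rH_sM$, then $M''$ is such a sum. We have $\Ex^0(M',P_\alpha)\cong\Ex^2(P_\alpha,M')^*=0$, because $\inn$ is surjective for $M'$. So the claim applies in both cases.
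\end{proof}

The next lemma is the source of all our piecewise linear formulas.

\begin{lem}\label{lem_max}
If $M$ is rigid and $\alpha\in\Gamma_s$, then
\begin{align*}
\hd_\alpha(M)&=\max\big(\hd_\alpha(\rS_sM),\ \chi_\alpha(M)-\soc_\alpha(M)\big),\\
\soc_\alpha(M)&=\max\big(\soc_\alpha(\rH_sM),\ \chi_\alpha(M)-\hd_\alpha(M)\big).
\end{align*}
\end{lem}
\begin{proof}
Consider the nonnegative numbers
\[
r=\big|\ker\out/(\ker\out\cap\im\inn)\big|,\qquad e=\big|\Ex^1(P_\alpha,M)\big|.
\]
The definitions and the Euler characteristic of \eqref{eq_local} give
\begin{gather*}
r=\hd_\alpha(M)-\hd_\alpha(\rS_sM)=\soc_\alpha(M)-\soc_\alpha(\rH_sM),\\
e=\hd_\alpha(M)+\soc_\alpha(M)-\chi_\alpha(M).
\end{gather*}
So it suffices to show that $r=0$ or $e=0$. If $r>0$, there is a homogeneous $v\in\ker\out$ which is not in $\im\inn$. Choose a graded complement of $\CC v$ in $V_\alpha$ containing $\im\inn$. This exhibits $P_\alpha\otimes v$ as a direct summand of the complex $M$. Then $\Ex^1(P_\alpha,M)$ is a summand of $\Ex^1(M,M)=0$.
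\end{proof}

\subsection{Weighted words}
A \emph{weighted word} is a formal expression $\ba=s_1^{a_1}\cdots s_m^{a_m}$, where the $s_j$ are colors and the $a_j$ are real numbers. We put $\langle t,\ba\rangle=\sum_jC_{ts_j}a_j$.

\begin{dfn}
Let $M$ be linear, and put $M_0=M$ and $M_j=\rS_{s_j}M_{j-1}$. We say that $\ba$ is a \emph{socle word} for $M$ if $M_m=0$ and
\[
\soc_\alpha(M_{j-1})=a_jw_\alpha\qquad\text{for all $j$ and all $\alpha\in\Gamma_{s_j}$.}
\]
\emph{Head words} are defined in the same way, using $\rH$ and $\hd$.
\end{dfn}

If $\ba$ is a socle word or a head word for $M$, and $\alpha\in\Gamma_t$, then
\begin{equation}\label{eq_dims}
|V_\alpha(M)|=w_\alpha\sum_{j:\,s_j=t}a_j,\qquad \chi_\alpha(M)=w_\alpha\langle t,\ba\rangle.
\end{equation}
The second equality follows from the first and \eqref{eq_weights}.

\begin{dfn}
Given a weighted word $\ba$ and a color $t$, put $h_m=0$ and
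\begin{equation}\label{eq_peel}
h_{j-1}=\begin{cases}
\max\big(h_j,\ a_j+\sum_{l>j}C_{ts_l}a_l\big)&\text{if $s_j=t$,}\\
h_j&\text{otherwise.}
\end{cases}
\end{equation}
Let $\varepsilon_t(\ba)=h_0$. Let $\pi_t(\ba)$ be the word with the same letters as $\ba$ and with exponents $a_j-h_{j-1}+h_j$. The \emph{transpose} of $\ba$ along a sequence of colors $\uu=t_1\cdots t_p$ is
\[
T_{\uu}(\ba)=t_1^{b_1}\cdots t_p^{b_p},\qquad b_i=\varepsilon_{t_i}\big(\pi_{t_{i-1}}\cdots\pi_{t_1}(\ba)\big).
\]
\end{dfn}

\begin{exa}\label{exa_transpose}
Let $C_{st}=C_{ts}=-\sqrt2$ and $\rho=1+\sqrt2$. We transpose $\ba=s^1t^\rho s^\rho t^1f^1$ along $fstst$:
\[
\begin{array}{c|c|ccccc}
\text{color}&\varepsilon&s&t&s&t&f\\ \hline
 & &1&\rho&\rho&1&1\\
f&1&1&\rho&\rho&1&0\\
s&1&1&\rho&\sqrt2&1&0\\
t&\rho&1&1&\sqrt2&0&0\\
s&\rho&0&1&0&0&0\\
t&1&0&0&0&0&0
\end{array}
\]
The result is $f^1s^1t^\rho s^\rho t^1$. The word $t^1s^\rho t^\rho s^1f^1$ has the same transpose.
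\end{exa}

Fix an integer $n\geq1$ and a list of all the colors, and let $\uc$ be the concatenation of $n+1$ copies of this list.

\begin{thm}[Transposition]\label{thm_transpose}
Let $M$ be a rigid linear complex, concentrated in $n+1$ consecutive cohomological degrees. Let $\uu$ be $\uc$, or $s\uc$ for some color $s$. If $\ba$ is a socle word for $M$, then $T_{\uu}(\ba)$ is a head word for $M$. If $\ba$ is a head word for $M$, then $T_{\uu}(\ba)$ is a socle word for $M$.
\end{thm}
\begin{proof}
Let $\ba$ be a socle word, with successive quotients $M_j$. These are rigid by Lemma \ref{lem_Mukai}. Fix a color $t$ and $\alpha\in\Gamma_t$. We show by descending induction that
\begin{equation}\label{eq_claim}
\hd_\alpha(M_j)=h_jw_\alpha.
\end{equation}
This is clear for $j=m$. If $s_j\neq t$, then passing from $M_{j-1}$ to $M_j$ only removes closed generators of another color. This changes neither $V_\alpha$ nor $\im\inn$. If $s_j=t$, then \eqref{eq_dims} gives
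\[
\chi_\alpha(M_{j-1})-\soc_\alpha(M_{j-1})=\Big(a_j+\sum_{l>j}C_{ts_l}a_l\Big)w_\alpha,
\]
and the first formula of Lemma \ref{lem_max} becomes \eqref{eq_peel}. This proves \eqref{eq_claim}. In particular, $\hd_\alpha(M)=\varepsilon_t(\ba)w_\alpha$.

By \eqref{eq_commute} we have $\rS_{s_j}(\rH_tM_{j-1})\cong\rH_tM_j$. Hence, for $\beta\in\Gamma_{s_j}$,
\[
\soc_\beta(\rH_tM_{j-1})=|V_\beta(\rH_tM_{j-1})|-|V_\beta(\rH_tM_j)|=(a_j-h_{j-1}+h_j)w_\beta.
\]
So $\pi_t(\ba)$ is a socle word for $\rH_tM$. This complex is rigid, and we can repeat the argument for each letter of $\uu$.

It remains to see that we end with the zero complex. The image of $\inn$ vanishes in the lowest cohomological degree of a complex. Thus removing the heads along one copy of the list of colors kills that degree, and $n+1$ copies kill everything.

For a head word, the $M_j$ are the successive subcomplexes, and we exchange $\rH$ with $\rS$ and $\hd$ with $\soc$. If $s_j\ne t$, the subcomplex $M_j\subset M_{j-1}$ has the same $V_\alpha$ and the same $\ker\out$. If $s_j=t$, we use the second formula of Lemma \ref{lem_max}. The process ends with zero because the generators of highest cohomological degree are closed.
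\end{proof}

\subsection{The effect of a generator}
We now carry out Gaussian elimination once and for all.

\begin{pro}\label{pro_twist}
Let $E$ be minimal, with layers $M^k$, and let $E'$ be the minimal model of $F_sE$, with layers $N^k$. Then $E$ and $E'$ have the same generators in the colors different from $s$. For all $k$ and all $\alpha\in\Gamma_s$ we have:
\begin{enumerate}
\item\label{item_core} $\rH_s\rS_sN^k\cong\rS_s\rH_sM^k$;
\item\label{item_shift} $\soc_\alpha(N^k)=\hd_\alpha(M^{k-1})$;
\item\label{item_sum} $\hd_\alpha(\rS_sN^k)+\soc_\alpha(\rH_sM^k)=-\chi_\alpha(\rS_s\rH_sM^k)$.
\end{enumerate}
\end{pro}
\begin{proof}
The complex $F_sE$ is the cone of $\bigoplus_{\alpha\in\Gamma_s}P_\alpha\otimes e_\alpha E\to E$. So it has the generators of $E$, together with generators $[x]$ at $\alpha$, depending linearly on $x\in e_\alpha E$, such that
\[
d[x]=x-[dx].
\]
We have $e_\alpha E=V_\alpha\oplus U_\alpha\oplus z_\alpha V_\alpha$, and we use the maps \eqref{eq_local} of $\gr E$. If $v\in V_\alpha$ and $u\in U_\alpha$ come from $M^k$, then $[v]$, $[u]$ and $[z_\alpha v]$ have levels $k-1$, $k$ and $k+1$. Choose graded decompositions
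\[
U_\alpha=\ker\inn\oplus U'_\alpha,\qquad V_\alpha=\im\inn\oplus V'_\alpha.
\]
Consider the subcomplex generated by the $[v]$ and the $[u']$, for $v\in V_\alpha$ and $u'\in U'_\alpha$, and by their differentials
\[
d[v]=v-[\out\,v]-[d_2v],\qquad d[u']=u'-[z_\alpha\inn\,u'].
\]
As $\inn$ is injective on $U'_\alpha$, these four families are linearly independent modulo the radical. So the subcomplex is contractible and is a direct summand in each degree, and the quotient is homotopy equivalent to $F_sE$.

The generators of the quotient are those of $E$ of color different from $s$, the $[u]$ with $u\in\ker\inn$, and the $[z_\alpha v']$ with $v'\in V'_\alpha$. Here $d[u]=u$, while $d[z_\alpha v']$ has length two. The differential of a generator of another color is obtained from the one in $E$ by a substitution of the form
\[
v=[\out\,v]+[z_\alpha v']+(\text{terms of positive length}),\qquad v\in V_\alpha,
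\]
with $v'\in V'_\alpha$ depending on $v$. Notice that $\out\,v\in\ker\inn$. The quotient is therefore minimal, so it is $E'$. The components of $d_1$ between colors different from $s$ are unchanged.

Let $\inn^k$ and $\out^k$ be the maps \eqref{eq_local} of $M^k$. We have found that
\begin{equation}\label{eq_newV}
V_\alpha(N^k)=\ker\inn^k\oplus\coker\inn^{k-1}.
\end{equation}
The new map $\out$ is the inclusion on the first summand and zero on the second. This gives \ref{item_shift}. The first component of the new map $\inn$ is $\theta=\out^k\circ\inn^k$.

Hence $\rS_sN^k$ has $\ker\inn^k$ at $\alpha$, and $\rH_s\rS_sN^k$ has $\im\theta$, with the maps $\theta:U_\alpha\to\im\theta$ and $\im\theta\subset U_\alpha$. The complex $\rS_s\rH_sM^k$ has the same description, because $\out^k$ identifies $\im\inn^k/(\im\inn^k\cap\ker\out^k)$ with $\im\theta$. This gives \ref{item_core}. Finally, the left hand side of \ref{item_sum} is
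\[
\big(|\ker\inn^k|-|\im\theta|\big)+\big(|\im\inn^k|-|\im\theta|\big)=|U_\alpha(M^k)|-2|\im\theta|.\qedhere
\]
\end{proof}

\begin{rmk}\label{rmk_exp}
By \eqref{eq_newV}, the numbers of generators, counted with the sign $(-1)^k$ in level $k$, transform by the simple reflections. Take the free group of rank three with $X=\emptyset$ and $g=f$, and apply its generators cyclically. The signed counts created at the successive steps satisfy $v_j=1+2v_{j-1}+2v_{j-2}-v_{j-3}$. They are $1,3,9,24,64,\dots$, so minimal complexes can have exponential size.
\end{rmk}

\begin{dfn}
Given a weighted word $\ba$ and a color $s$, write
\[
T_{s\uc}(\ba)=s^{p}\,\ba',\qquad T_{s\uc}(\ba')=s^{q}\,\ba'',
\]
so that $p=\varepsilon_s(\ba)$. We put
\[
\Theta_s(\ba)=T_{\uc}\Big(s^{-q-\langle s,\ba''\rangle}\;T_{\uc}(\ba'')\Big).
\]
\end{dfn}

\begin{thm}\label{thm_update}
Let $\uom$ have fewer than $n$ letters.
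\begin{enumerate}
\item If the $\ba^k$ are socle words for the layers of $E_{\uom}$, then the words
$s^{\varepsilon_s(\ba^{k-1})}\,\Theta_s(\ba^k)$
are socle words for the layers of $E_{\sigma_s\uom}$.
\item If the $\ba^k$ are head words for the layers of $E_{\uom}$, then the words
$s^{\varepsilon_s(\ba^{k+1})}\,\Theta_s(\ba^k)$
are head words for the layers of $E_{\sigma_s^{-1}\uom}$.
\end{enumerate}
\end{thm}
\begin{proof}
Each $F_s^{\pm1}$ has two terms, so each complex below lies in $n+1$ consecutive cohomological degrees. The layers, and all complexes obtained from them by $\rH_s$ and $\rS_s$, are rigid by Theorem \ref{thm_rigid} and Lemma \ref{lem_Mukai}. Thus Theorem \ref{thm_transpose} applies at every step. Let $\ba'$, $\ba''$ and $q$ be attached to $\ba=\ba^k$ as in the definition.
\begin{enumerate}
\item Apply Proposition \ref{pro_twist} to $E=E_{\uom}$. Then $\ba'$ is a head word for $\rH_sM^k$, and $s^q\ba''$ is a socle word for it. So $\ba''$ is a socle word for $\rS_s\rH_sM^k\cong\rH_s\rS_sN^k$, and $T_{\uc}(\ba'')$ is a head word for this complex. By part \ref{item_sum} of the proposition and \eqref{eq_dims},
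\[
\hd_\alpha(\rS_sN^k)=\big(-q-\langle s,\ba''\rangle\big)w_\alpha\qquad\text{for $\alpha\in\Gamma_s$.}
\]
Hence $s^{-q-\langle s,\ba''\rangle}T_{\uc}(\ba'')$ is a head word for $\rS_sN^k$, and $\Theta_s(\ba^k)$ is a socle word for it. By part \ref{item_shift}, $\soc_\alpha(N^k)=\varepsilon_s(\ba^{k-1})w_\alpha$, as required.
\item Apply Proposition \ref{pro_twist} to $E=E_{\sigma_s^{-1}\uom}$, so that $E'\cong E_{\uom}$. Now $\ba'$ is a socle word for $\rS_sN^k$, and $s^q\ba''$ is a head word for it. So $T_{\uc}(\ba'')$ is a socle word for $\rH_s\rS_sN^k\cong\rS_s\rH_sM^k$. By part \ref{item_sum}, $s^{-q-\langle s,\ba''\rangle}T_{\uc}(\ba'')$ is a socle word for $\rH_sM^k$, so $\Theta_s(\ba^k)$ is a head word for it. By part \ref{item_shift}, $\hd_\alpha(M^k)=\soc_\alpha(N^{k+1})=\varepsilon_s(\ba^{k+1})w_\alpha$.\qedhere
\end{enumerate}
\end{proof}

\begin{exa}
Let $S=\{s,t\}$ with $m_{st}=4$, and take $X=\emptyset$ and $g=f$. The complex $E_{\sigma_s\sigma_s}$ has two layers, with head words $s^1f^1$ in level $0$ and $s^1$ in level $1$. The complexes $E_{\sigma_s\sigma_t\sigma_s\sigma_t}$ and $E_{\sigma_t\sigma_s\sigma_t\sigma_s}$ have one layer each, with head words $s^1t^\rho s^\rho t^1f^1$ and $t^1s^\rho t^\rho s^1f^1$. By Example \ref{exa_transpose} these have the same transpose, as the braid relation predicts.
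\end{exa}

\subsection{The word problem}
By an \emph{operation} we mean a sum, a difference or a maximum of two real numbers, or the multiplication of a real number by an entry of $C$.

\begin{pro}\label{pro_program}
Suppose that there are $r$ colors and that $\uom$ has $n$ letters. Starting from the numbers $0$ and $1$, one can compute socle words for all layers of $E_{\uom}$ by a sequence of $O(r^2n^4)$ operations. This sequence does not depend on the values obtained along the way.
\end{pro}
\begin{proof}
For the empty word, the only nonzero layer is in level $0$, and it has the socle word $g^1$. We read $\uom$ from right to left and apply Theorem \ref{thm_update}. Before and after each negative letter we apply $T_{\uc}$, to pass between socle words and head words.

Each letter extends the range of the nonzero layers by at most one, so only the levels $|k|\le n$ matter. All words have at most $m=r(n+1)+1$ letters. By keeping a running sum in \eqref{eq_peel}, one computes $\varepsilon_t$ and $\pi_t$ in $O(m)$ operations, and a transpose in $O(m^2)$. There are at most six transposes for each level and each letter of $\uom$.
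\end{proof}

\begin{thm}\label{thm_main}
Consider the problem of deciding whether a braid word $\uom$ with $n$ letters represents an element of $A_X$.
\begin{enumerate}
\item It can be solved in time polynomial in the size of the whole input $\big((m_{st}),X,\uom\big)$, where the finite $m_{st}$ are written in binary.
\item For a fixed Coxeter matrix, it can be solved in $O(n^5)$ bit operations.
\end{enumerate}
\end{thm}
\begin{proof}
By Proposition \ref{pro_twist}, the $F_s^{\pm1}$ with $s\in S$ do not change the generators of colors $f$ and $o$ of a minimal complex. So, for $\gamma\in\Gamma_f$, we have $F_{\uom}P_\gamma\simeq P_\gamma$ if and only if the minimal model of $F_{\uom}P_\gamma$ has no generator with color in $S$. By Theorem \ref{thm_OAI} \ref{item_detect}, we have to decide whether this holds for all $\gamma\in\Gamma_f$.
\begin{enumerate}
\item Use the given coloring, with $g=f$. Compute socle words for the layers of $E_{\uom}$, and let $\nu$ be the sum of all the exponents of letters in $S$. By \eqref{eq_dims}, we have $\nu=0$ if and only if $E_{\uom}$ has no generator with color in $S$. Applying \eqref{eq_dims} at a vertex of weight $1$ in each color shows that $\nu$ is a sum of weighted dimensions. All weights are at least $1$, so
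\[
\nu=0\qquad\text{or}\qquad\nu\ge1.
\]
It is therefore enough to know $\nu$ up to an error of $1/4$.

By Proposition \ref{pro_program}, the number $\nu$ is computed by $N=O(r^2n^4)$ operations, where $r=|S|+2$. We perform them in fixed point arithmetic, with $b=2N+2$ binary digits after the point. Each $C_{st}$ is replaced by an approximation in $[-2,2]$ with error at most $2^{-b}$. Such an approximation can be computed in time polynomial in $b$ and $\log m_{st}$.

The exact results of the first $j$ operations have absolute value at most $2^j$. We claim that their errors are at most $4^j2^{-b}$. A sum or a difference at most doubles the largest previous error, and a maximum does not increase it. A multiplication at step $j$, followed by rounding, has error at most
\[
\big(2\cdot4^{j-1}+2^{j-1}+1\big)2^{-b}\le4^j2^{-b}.
\]
This proves the claim, so the final error is at most $1/4$. We have made $N$ operations on numbers with $O(N)$ digits, which takes polynomial time.

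\item Now $Z$ is fixed, and we use the discrete coloring. Then $F_{\uom}$ is a product of $O(n)$ complexes $F_\alpha^{\pm1}$. We take each $\gamma\in\Gamma_f$ in turn as the base color. Proposition \ref{pro_program} and \eqref{eq_dims} give the number of generators at each vertex of the minimal model of $F_{\uom}P_\gamma$, in $O(n^4)$ operations on integers.

Each $F_\alpha^{\pm1}$ multiplies the number of generators by at most $1+\dim Z$. Every integer in the computation is bounded, in absolute value, by a constant times the number of generators of one of the intermediate complexes. So it has $O(n)$ digits, and each operation costs $O(n)$ bit operations.\qedhere
\end{enumerate}
\end{proof}

Membership of $x$ in a parabolic subgroup $yA_Xy^{-1}$ is decided by applying the theorem to $y^{-1}xy$. Birget, Ol'shanskii, Rips and Sapir \cite{BORS} proved that a finitely generated group has its word problem in NP if and only if it embeds in a finitely presented group with polynomially bounded Dehn function. So we also obtain the following.

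\begin{cor}
Every Artin group of finite rank embeds in a finitely presented group with polynomially bounded Dehn function.
\end{cor}

\begin{rmk}
The socle words are a complete invariant. With $g=f$, attach to $x\in A$ the socle words of the layers along the infinite repetition of the list of colors. These have finitely many nonzero exponents, and are obtained from any other socle words by two transpositions. They only depend on the coset $xA_X$. Conversely, suppose that $x$ and $y$ have the same words. Applying Theorem \ref{thm_update} along a word for $x^{-1}$ shows that $1$ and $x^{-1}y$ have the same words, so $x^{-1}y\in A_X$.
\end{rmk}

\subsection{Morphism spaces}
The same coordinates give the dimensions of the morphism spaces between Rouquier complexes. For braid groups these are given by intersection numbers of arcs \cite{KS}.

\begin{cor}
Fix the Coxeter matrix. Given vertices $\alpha,\beta$ and words of length at most $n$ for $x,y\in A$, the total dimension of the cohomology of $\Homb(F_xP_\alpha,F_yP_\beta)$ can be computed in $O(n^5)$ bit operations.
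\end{cor}
\begin{proof}
Use the discrete coloring with base color $\beta$. Let $E$ be the minimal model of $F_{x^{-1}y}P_\beta$, and let $M=\gr E$. We need the cohomology of $\Homb(P_\alpha,E)$. If $E$ has a single generator, at a vertex $\gamma$, its dimension is $\dim e_\alpha Ze_\gamma$. Otherwise we claim that its dimension is
\[
2\max\big(\hd_\alpha(M),\soc_\alpha(M)\big)-\chi_\alpha(M).
\]
This number is computed, layer by layer, by Proposition \ref{pro_program} and Theorem \ref{thm_transpose}.

Consider the map $\delta:\ker\out\to\coker\inn$ of Lemma \ref{lem_filtration}. If it is not injective, there is a closed homogeneous map $P_\alpha\to E$ with nonzero component of length $0$. If it is not surjective, then by \eqref{eq_pairing} there is such a map $E\to P_\alpha$. If both existed, their composition would be a closed endomorphism of $E$ whose component of length $0$ has rank one. By Theorem \ref{thm_rigid} this component is a scalar, which is impossible when $E$ has more than one generator.

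So $\delta$ has maximal rank, and its kernel and cokernel contribute the absolute value of $\hd_\alpha(M)-\soc_\alpha(M)$. Adding $\dim\Ex^1(P_\alpha,M)=\hd_\alpha(M)+\soc_\alpha(M)-\chi_\alpha(M)$ proves the claim.
\end{proof}

\end{document}
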